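\documentclass[12pt,leqno]{amsart}
\usepackage{enumerate,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}^{n-1}}
\newcommand{\cK}{\mathcal{K}_e^n}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}_q}
\newcommand{\tV}{\widetilde V}
\newcommand{\tC}{\widetilde C}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On the even dual Minkowski problem for $q>n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the even dual Minkowski problem for every $q>n$, up to a linear transformation. A nonzero finite even measure $\mu$ on $\bS$ has a linear image which is the $q$-th dual curvature measure of an origin-symmetric convex body if and only if
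$\mu(L\cap\bS)<\frac{q-n+\dim L}{q}\,\mu(\bS)$
for every proper subspace $L$. Necessity was proved by Henk and Pollehn for $q\ge n+1$. We prove it for all $q>n$, and we prove sufficiency by a max-min argument over bodies and ellipsoids. We then show that the linear transformation cannot be omitted: for a fixed Euclidean structure, solvability is not determined by the masses of subspaces. Finally, we give a topological condition on these masses under which the problem is solvable for every Euclidean structure, and even for every symmetric reference star body.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}

A Minkowski problem asks which measures on the sphere arise as first variations of a given geometric functional. In Lutwak's dual Brunn-Minkowski theory, the basic functionals are the dual quermassintegrals
\[
 \tV_q(K)=\frac1n\int_{\bS}\rho_K(\theta)^q\,d\theta,
\]
where $\rho_K$ is the radial function of a convex body $K\subset\R^n$, $n\ge2$. Their first variations are the dual curvature measures of Huang, Lutwak, Yang and Zhang \cite{HLYZ16}. Lutwak, Yang and Zhang \cite{LYZ18} allowed a star body $Q$ in place of the Euclidean ball and defined
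\begin{equation}\label{def-C}
 \tC_q(K,Q,\eta)=\frac1n\int_{\{\theta\in\bS:\ \nu_K(\theta)\in\eta\}}\rho_K^q\,\rho_Q^{n-q}\,d\theta,\qquad \eta\subset\bS .
\end{equation}
Here $\nu_K(\theta)$ is the outer unit normal of $K$ at $\rho_K(\theta)\theta$. The original measure is $\tC_q(K,\cdot)=\tC_q(K,B_2^n,\cdot)$. We write $\cK$ for the class of origin-symmetric convex bodies in $\R^n$.

\begin{prob}[\cite{HLYZ16}, even case]\label{problem}
Given $q$, characterize the even measures $\mu$ on $\bS$ for which $\mu=\tC_q(K,\cdot)$ for some $K\in\cK$.
\end{prob}

Throughout, a subspace $L$ is \emph{proper} if $0<\dim L<n$. We abbreviate $\mu(L\cap\bS)$ to $\mu(L)$, and $\mu(\bS)$ to $|\mu|$.

For $0<q\le n$ the answer is known, and it is expressed through the masses $\mu(L)$. When $q=n$, it is the subspace concentration condition of B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ13}. When $0<q<n$, it is the subspace mass inequality
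\[
 \frac{\mu(L)}{|\mu|}<\min\Bigl\{\frac{\dim L}{q},1\Bigr\},
\]
by \cite{HLYZ16,BHP18,Zha18,BLYZZ19}. In both cases a solution is found by maximizing
\begin{equation}\label{naive}
 \log\tV_q(K)-\frac q{|\mu|}\int_{\bS}\log h_K\,d\mu .
\end{equation}

The range $q>n$ behaves differently. Sadovsky and Zhang \cite{SZ25} proved the Brunn-Minkowski inequality for $\tV_q$ on $\cK$ when $0<q\le n$, and asked about larger $q$. Li, Wan and Zhang \cite{LWZ26} showed that it holds at $q=n+2$ and fails beyond, and Hu \cite{Hu26} proved it for all $n<q\le n+2$. The logarithmic version is the one which governs \eqref{naive}. It fails for every $q>n$, and so does uniqueness in Problem~\ref{problem}; see \cite{LWZ26,XY26}.

As for existence, smooth positive even densities are dual curvature measures by Li, Sheng and Wang \cite{LSW20}. For general measures there is the following obstruction.

\begin{thm}[Henk-Pollehn \cite{HP18}]\label{thm-HP}
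Let $q\ge n+1$ and $K\in\cK$. Then $\mu=\tC_q(K,\cdot)$ satisfies
\begin{equation}\label{HP}
 \frac{\mu(L)}{|\mu|}<\frac{q-n+\dim L}{q}\qquad\text{for every proper subspace }L .
\end{equation}
\end{thm}

Two questions remain. Is \eqref{HP} necessary when $n<q<n+1$? Is it sufficient? The second question cannot be approached by maximizing \eqref{naive}. That functional is unbounded as soon as $\mu(L)/|\mu|>\dim L/q$ for one proper subspace, which \eqref{HP} allows.

For $A\in GL(n)$, let the \emph{linear image} $A_*\mu$ be the push-forward of $\mu$ under $u\mapsto Au/|Au|$. All the subspace conditions above are invariant under this operation. For $0<q\le n$, therefore, the answer to Problem~\ref{problem} does not depend on the choice of the Euclidean structure. Our main result gives the complete answer for $q>n$ when this choice is left free.

\begin{thm}\label{thm-main}
Let $q>n$, and let $\mu$ be a nonzero finite even Borel measure on $\bS$. The following are equivalent.
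\begin{enumerate}[(i)]
\item $\mu$ satisfies \eqref{HP}.
\item $\mu=\tC_q(K,E,\cdot)$ for some $K\in\cK$ and some origin-centered ellipsoid $E$.
\item $A_*\mu=\tC_q(K,\cdot)$ for some $K\in\cK$ and some $A\in GL(n)$.
\end{enumerate}
\end{thm}

In particular, Theorem~\ref{thm-HP} holds for all $q>n$. Our second result shows that $A$ is really needed.

\begin{thm}\label{thm-fail}
For every $q>n$ there are even probability measures $\mu$ and $\mu'$ on $\bS$ which satisfy \eqref{HP} and
\[
 \mu(L)=\mu'(L)\qquad\text{for every subspace }L,
\]
such that $\mu'=\tC_q(K,\cdot)$ for some $K\in\cK$, whereas $\mu\ne\tC_q(K,\cdot)$ for every $K\in\cK$.
\end{thm}

Thus, for a fixed Euclidean structure, neither \eqref{HP} nor any other condition on the masses of subspaces is both necessary and sufficient. One may still ask when these masses force solvability. Call a proper subspace $L$ \emph{heavy} if
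\[
 \frac{\mu(L)}{|\mu|}>\frac{\dim L}{q}.
\]
Let $\cT(\mu)$ be the simplicial complex whose vertices are the heavy subspaces and whose simplices are their chains under inclusion. The empty complex is regarded as not contractible.

\begin{thm}\label{thm-top}
Let $q>n$, and let $\mu$ be a nonzero finite even Borel measure on $\bS$ such that $\mu(L)/|\mu|\ne\dim L/q$ for every proper subspace $L$. If $\cT(\mu)$ is not contractible, then for every origin-symmetric star body $Q$ there is $K\in\cK$ with $\tC_q(K,Q,\cdot)=\mu$.
\end{thm}

The empty complex corresponds to the subspace mass inequality, where direct maximization applies. In all other cases \eqref{naive} has no maximum. Theorem~\ref{thm-top} is only a sufficient condition, and we do not obtain a characterization for a fixed Euclidean structure.

The necessity of \eqref{HP} rests on an averaged trapezoid inequality for symmetric convex bodies, proved with Brunn's theorem. For sufficiency we split $\mu$ into an isotropic part and a remainder. The splitting comes from the scatter estimators of Kent and Tyler \cite{KT91}, whose existence condition turns out to be exactly \eqref{HP}. The remainder is used to attach an ellipsoid to each body. Minimizing over this ellipsoid turns \eqref{naive} into a functional which can be maximized as in \cite{BLYZ13}.

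The proof of Theorem~\ref{thm-top} detects a critical point through the topology of high level sets. This scheme is familiar from supercritical Liouville-type equations \cite{DM08}. Topological methods have also been applied to the supercritical $L_p$ Minkowski problem \cite{GLW22} and to the discrete dual Minkowski problem \cite{Mon26}.

Section~\ref{sec-2} fixes notation. Sections~\ref{sec-3} and~\ref{sec-4} prove the two directions of Theorem~\ref{thm-main}. Section~\ref{sec-5} contains a compactness result and the proof of Theorem~\ref{thm-fail}. Theorem~\ref{thm-top} is proved in Section~\ref{sec-6}, and Section~\ref{sec-7} lists some of its consequences.

\section{Preliminaries}\label{sec-2}

From now on $q>n$ and $\alpha=q-n>0$. We refer to \cite{Sch14} for standard facts about convex bodies. Star bodies have positive continuous radial functions, and $\|\cdot\|_Q$ is the Minkowski functional of $Q$.

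\subsection{Weighted cone-volume measures}

By a \emph{weight} we mean a continuous even function $W\ge0$ on $\R^n$ which is homogeneous of degree $\alpha$ and positive almost everywhere. For $K\in\cK$, extend $\nu_K$ to almost all of $\R^n$ as a $0$-homogeneous map, and put
\begin{equation}\label{def-CW}
\begin{split}
 J_W(K)&=\int_KW\,dx=\frac1q\int_{\bS}W\rho_K^q\,d\theta,\\
 C_W(K,\eta)&=\int_K\mathbf 1_\eta(\nu_K)\,W\,dx
 =\frac1q\int_{\partial K}\mathbf 1_\eta(\nu_K)\,W\,\ip{x}{\nu_K}\,d\cH^{n-1}.
\end{split}
\end{equation}
Let $m_W(K)=C_W(K,\cdot)/J_W(K)$. This is an even probability measure which is not concentrated on any proper subspace.

For $W=\|\cdot\|_Q^\alpha$ we have $\tC_q(K,Q,\cdot)=\frac qnC_W(K,\cdot)$. This measure is homogeneous of degree $q$ in $K$. Hence we may always normalize $|\mu|=1$ and solve $m_W(K)=\mu$.

A change of variables gives
\begin{equation}\label{covariance}
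 m_{W\circ A}(A^{-1}K)=(A^{\mathsf T})_*\,m_W(K),\qquad A\in GL(n).
\end{equation}
In particular, statements (ii) and (iii) of Theorem~\ref{thm-main} are equivalent.

\begin{lem}\label{lem-var}
Let $K\in\cK$ and let $W$ be a weight.
\begin{enumerate}[(i)]
\item If $K_j\to K$ in $\cK$ and the weights $W_j$ converge to $W$ locally uniformly, then $m_{W_j}(K_j)\to m_W(K)$ weakly.
\item Let $g\in C(\bS)$ be even, and let $K_t$ be the Wulff shape of $h_Ke^{tg}$. If the weights $W_t$ converge to $W$ locally uniformly as $t\to0$, then
\[
 \log J_{W_t}(K_t)-\log J_{W_t}(K)=tq\int_{\bS}g\,dm_W(K)+o(t).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (i), note that $\nu_{K_j}\to\nu_K$ almost everywhere, and apply dominated convergence. For (ii), we have
\[
 \log\rho_{K_t}(\theta)=\min_{u:\,\ip{\theta}{u}>0}\bigl(\log h_K(u)+tg(u)-\log\ip{\theta}{u}\bigr).
\]
At $t=0$, the minimum is attained only at $\nu_K(\theta)$ for almost every $\theta$. Hence the quotients $(\rho_{K_t}^q-\rho_K^q)/t$ are uniformly bounded and converge almost everywhere to $q\rho_K^q\,g(\nu_K)$; compare \cite[Section 4]{HLYZ16}. The claim follows from \eqref{def-CW}.
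\end{proof}

\subsection{Order complexes}

The order complex of a partially ordered set has the finite chains as its simplices. An order-preserving map induces a simplicial map. We use the order homotopy theorem \cite[Theorem 10.11]{Bjo95}: if $\varphi$ and $\psi$ are order-preserving and $\varphi(p)\le\psi(p)$ for all $p$, then the induced maps are homotopic.

\section{Necessity for all $q>n$}\label{sec-3}

\subsection{An averaged trapezoid inequality}

When $\alpha<1$, the function $|s|^\alpha$ is not convex, and the trapezoid rule may underestimate its integral over an interval. The next lemma shows that this cannot happen on average over parallel chords of a symmetric convex body.

\begin{lem}\label{lem-trapezoid}
Let $C\subset\R^k\times\R$ be an origin-symmetric convex body, and let $D_0$ be its projection onto $\R^k$. Write $[a(y),b(y)]$ for the fiber of $C$ over $y\in D_0$. Then
\[
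 \delta(C):=\int_{D_0}\frac{b-a}{2}\bigl(|a|^\alpha+|b|^\alpha\bigr)\,dy-\int_C|s|^\alpha\,dy\,ds>0 .
\]
\end{lem}

\begin{proof}
The function $w(s)=|s|^\alpha$ is locally absolutely continuous. Integration by parts on each fiber gives
\[
 \delta(C)=\frac12\int_C\bigl[(s-a(y))-(b(y)-s)\bigr]w'(s)\,dy\,ds .
\]
For $(y,s)\in C$,
\[
 s-a(y)=\int_0^\infty\mathbf 1_C(y,s-\tau)\,d\tau,\qquad
 b(y)-s=\int_0^\infty\mathbf 1_C(y,s+\tau)\,d\tau .
\]
Let $v_\tau(r)$ be the volume of the set of $y$ for which both points $(y,r\pm\tau/2)$ belong to $C$. By Fubini's theorem,
\begin{equation}\label{delta}
 \delta(C)=\frac12\int_0^\infty\!\!\int_\R\bigl[v_\tau(s-\tau/2)-v_\tau(s+\tau/2)\bigr]w'(s)\,ds\,d\tau .
\end{equation}

Now $v_\tau$ is the parallel section function of the origin-symmetric convex set
\[
 \bigl(C+(0,\tau/2)\bigr)\cap\bigl(C-(0,\tau/2)\bigr).
\]
By Brunn's theorem, it is even and nonincreasing on $[0,\infty)$. So the bracket in \eqref{delta} is nonnegative for $s>0$ and nonpositive for $s<0$, and the integrand is nonnegative.

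Finally, the integral of the bracket over $s>0$ equals $\int_{-\tau/2}^{\tau/2}v_\tau$, which is positive for small $\tau$. Since $w'>0$ on $(0,\infty)$, we conclude that $\delta(C)>0$.
\end{proof}

For an origin-symmetric convex body $D\subset\R^k$, let $\sigma_D$ be the measure on $\partial D$ determined by
\[
 \int_D\phi\,dy=\int_{\partial D}\int_0^1\phi(ry)\,r^{k-1}\,dr\,d\sigma_D(y).
\]

\begin{lem}\label{lem-onefiber}
Let $D\subset\R^k$ and $C\subset D\times\R$ be origin-symmetric convex bodies, and let $g(y)=\int_\R\mathbf 1_C(y,s)|s|^\alpha\,ds$. Then
\begin{equation}\label{lateral}
 \int_{\partial D}g\,d\sigma_D<(k+\alpha)\int_Dg\,dy .
\end{equation}
\end{lem}

\begin{proof}
Denote the left-hand side by $\Lambda$, and put $G=\int_Dg$. Let $t=1-\varepsilon$ with $\varepsilon>0$ small. We estimate $\int_Dg(ty)\,dy$ from both sides.

Let $y\in D_0$ and $\eta=(b(y)-a(y))/2$. The fiber over $-y$ is $[-b,-a]$, so the fiber over $0$ contains $[-\eta,\eta]$. By convexity, the fiber over $ty$ contains $[ta-\varepsilon\eta,\,tb+\varepsilon\eta]$. Since $b|b|^\alpha-a|a|^\alpha=(1+\alpha)g(y)$, it follows that
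\[
 g(ty)\ge g(y)+\varepsilon\bigl[\eta(|a|^\alpha+|b|^\alpha)-(1+\alpha)g(y)\bigr]+o(\varepsilon),
\]
uniformly in $y\in D_0$. Integrating, we obtain
\begin{equation}\label{lower}
 \int_Dg(ty)\,dy\ge G+\varepsilon\bigl(\delta(C)-\alpha G\bigr)+o(\varepsilon).
\end{equation}

On the other hand, $rC\subset C$ gives $g(ry)\ge r^{1+\alpha}g(y)$ for $0<r<1$. Hence
\[
 \int_{D\setminus tD}g\ge\Lambda\int_t^1r^{k+\alpha}\,dr=\varepsilon\Lambda+o(\varepsilon),
\]
and therefore
\begin{equation}\label{upper}
 \int_Dg(ty)\,dy=t^{-k}\Bigl(G-\int_{D\setminus tD}g\Bigr)\le G+\varepsilon(kG-\Lambda)+o(\varepsilon).
\end{equation}
Comparing \eqref{lower} and \eqref{upper} yields $\Lambda\le(k+\alpha)G-\delta(C)$. Now apply Lemma~\ref{lem-trapezoid}.
\end{proof}

\subsection{Reduction to one-dimensional fibers}

\begin{proof}[Proof of Theorem~\ref{thm-main}, (iii)$\Rightarrow$(i)]
Condition \eqref{HP} is invariant under linear images, so we may assume that $A=\Id$. Let $L$ be a proper subspace of dimension $k$, let $P$ be the orthogonal projection onto $L$, and let $D=PK$. For a weight $W$, put
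\[
 g_W(y)=\int_{K\cap(y+L^\perp)}W\,d\cH^{n-k},\qquad y\in D .
\]

A smooth boundary point of $K$ has its normal in $L$ exactly when it lies over $\partial D$. Thus $C_W(K,L)$ is the integral of $W$ over the cone
\[
 \{rx:\ x\in K,\ Px\in\partial D,\ 0\le r\le1\}.
\]
For $y\in\partial D$, the fiber of this cone over $ry$ is $r$ times the fiber of $K$ over $y$. Hence
\[
 C_W(K,L)=\frac1q\int_{\partial D}g_W\,d\sigma_D,\qquad J_W(K)=\int_Dg_W .
\]
We must therefore prove \eqref{lateral} for $g=g_W$ with $W=|x|^\alpha$.

Since $|x|^\alpha=c\int_{\bS}|\ip{x}{\theta}|^\alpha\,d\theta$, it suffices to treat $W=|\ip{x}{\theta}|^\alpha$ with $\theta\notin L$. Let
\[
 f(y,s)=|\theta-P\theta|^{-1}\,\cH^{n-k-1}\bigl(\{x\in K:\ Px=y,\ \ip{x}{\theta}=s\}\bigr).
\]
This function is even, log-concave and upper semicontinuous. Its support is compact, lies in $D\times\R$, and is a neighborhood of the origin. Hence $C^\tau=\{f\ge\tau\}$ is an origin-symmetric convex body for $0<\tau<f(0)=\max f$. For every $y\in D$,
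\[
 g_W(y)=\int_\R f(y,s)|s|^\alpha\,ds=\int_0^{f(0)}\!\!\int_\R\mathbf 1_{C^\tau}(y,s)|s|^\alpha\,ds\,d\tau .
\]
Apply Lemma~\ref{lem-onefiber} to each $C^\tau$ and integrate in $\tau$.
\end{proof}

\section{Sufficiency up to a linear transformation}\label{sec-4}

In this section $\mu$ is an even probability measure satisfying \eqref{HP}. Equivalently,
\begin{equation}\label{HP2}
 q\,\mu(\bS\setminus L)>n-\dim L\qquad\text{for every subspace }L\ne\R^n ,
\end{equation}
where the case $L=\{0\}$ just says that $q>n$.

\subsection{Splitting off an isotropic part}

The minimization in the following lemma is that of Kent and Tyler \cite{KT91}. We give the proof for general measures.

\begin{lem}\label{lem-split}
There is $A\in GL(n)$ such that $qA_*\mu=\lambda+\kappa$, where $\lambda$ and $\kappa$ are even measures with the same null sets as $A_*\mu$, and
\begin{equation}\label{isotropic}
 \int_{\bS}u\otimes u\,d\lambda=\Id .
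\end{equation}
\end{lem}

\begin{proof}
For positive definite $M$, let
\[
 G(M)=q\int_{\bS}\log(1+\ip{Mu}{u})\,d\mu-\log\det M .
\]
Take a minimizing sequence $M_j$, with eigenvalues $\gamma_{1,j}\ge\dots\ge\gamma_{n,j}$. We may assume that the corresponding orthonormal eigenvectors converge to $e_1,\dots,e_n$. Put
\[
 U_i=\bigl\{u\in\bS:\ \max_{l\le i}|\ip{u}{e_l}|>2\delta\bigr\}.
\]
As $\delta\downarrow0$, the set $U_i$ increases to the complement of a subspace of dimension $n-i$. By \eqref{HP2}, we can fix $\delta\in(0,1)$ and $c>0$ with $q\mu(U_i)\ge i+c$ for $1\le i\le n$.

For large $j$ we have $\ip{M_ju}{u}\ge\delta^2\gamma_{i,j}$ on $U_i$. Set $s_i=\log^+\gamma_{i,j}$ and $s_{n+1}=0$. Since $U_1\subset\dots\subset U_n$,
\[
 \log(1+\ip{M_ju}{u})\ge2\log\delta+\sum_{i=1}^n(s_i-s_{i+1})\mathbf 1_{U_i}(u).
\]
Integrating, and using $\sum_i(i+c)(s_i-s_{i+1})=cs_1+\sum_is_i$, we get
\[
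 G(M_j)\ge2q\log\delta+c\log^+\gamma_{1,j}+\sum_{i=1}^n\log^+(1/\gamma_{i,j}).
\]
So the eigenvalues stay in a compact subset of $(0,\infty)$, and $G$ has a minimizer $M$.

With $A=M^{1/2}$, the equation $DG(M)=0$ reads
\[
 q\int_{\bS}\frac{Au\otimes Au}{1+|Au|^2}\,d\mu=\Id .
\]
It remains to take
\[
 \lambda=A_*\Bigl(\frac{q|Au|^2}{1+|Au|^2}\,\mu\Bigr),\qquad
 \kappa=A_*\Bigl(\frac{q}{1+|Au|^2}\,\mu\Bigr).\qedhere
\]
\end{proof}

By \eqref{covariance}, we may replace $\mu$ by $A_*\mu$. Thus we assume that $q\mu=\lambda+\kappa$. Taking the trace in \eqref{isotropic} gives $|\lambda|=n$, and so $|\kappa|=\alpha$. Neither measure is concentrated on a proper subspace.

\subsection{The ellipsoid attached to a body}

For $K\in\cK$ and an origin-centered ellipsoid $E$, define
\[
 \Psi(K,E)=\log\int_K\|x\|_E^\alpha\,dx+\int_{\bS}\log h_E\,d\kappa .
\]
Because $|\kappa|=\alpha$, this is unchanged when $E$ is dilated.

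\begin{lem}\label{lem-ellipsoid}
Among the ellipsoids of inradius $1$, the function $\Psi(K,\cdot)$ has a unique minimizer $E(K)$, and $E(K)$ depends continuously on $K$.
\end{lem}

\begin{proof}
Let $E$ have inradius $1$ and circumradius $R$. There are unit vectors $v,v'$ with
\[
 \|x\|_E\ge|\ip{x}{v}|,\qquad h_E(u)\ge\max\{1,R|\ip{u}{v'}|\}.
\]
Since $\kappa$ is not concentrated on a proper subspace, there is $\delta>0$, independent of $v'$, with $\kappa\{|\ip{u}{v'}|\ge\delta\}\ge\delta$. Hence $\Psi(K,E)\ge\delta\log R-C$, where $C$ is locally uniform in $K$. So minimizers exist, and they remain in a compact set when $K$ varies near a fixed body. Continuity will therefore follow from uniqueness.

Suppose that $E_0$ and $E_1$ are not dilates. By simultaneous diagonalization, they belong to a family $E_t$ with
\[
 \|x\|_{E_t}^2=\sum_le^{t\beta_l}(Tx)_l^2,\qquad
 h_{E_t}(u)^2=\sum_le^{-t\beta_l}(T^{-\mathsf T}u)_l^2,
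\]
where $T\in GL(n)$ and the $\beta_l$ are not all equal. The Cauchy-Schwarz inequality gives
\[
 h_{E_{1/2}}^2\le h_{E_0}h_{E_1},\qquad \|x\|_{E_{1/2}}^2<\|x\|_{E_0}\|x\|_{E_1}\quad\text{for almost every }x .
\]
One more application of it, now to the integral over $K$, shows that
\[
 2\Psi(K,E_{1/2})<\Psi(K,E_0)+\Psi(K,E_1).
\]
Thus $E_0$ and $E_1$ cannot both be minimizers.
\end{proof}

\subsection{The max-min problem}

In place of \eqref{naive}, we consider
\[
 \Phi(K)=\min_E\Psi(K,E)-q\int_{\bS}\log h_K\,d\mu .
\]
This functional is continuous on $\cK$. By John's theorem there is an ellipsoid $E$ with $K\subset E\subset\sqrt nK$. Using it as a competitor, we find
\begin{equation}\label{Phi-bound}
 \Phi(K)\le\log|K|-\int_{\bS}\log h_K\,d\lambda+\frac\alpha2\log n .
\end{equation}
The measure $\kappa$ has cancelled, and only the isotropic part remains.

\begin{prop}\label{prop-max}
The functional $\Phi$ attains its maximum on $\cK$.
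\end{prop}

\begin{proof}
Choose an orthogonal decomposition $\R^n=F_1\oplus\dots\oplus F_r$ into nonzero subspaces, with $r$ as large as possible, such that $\mu$ is concentrated on $\bigcup_iF_i$. By \eqref{isotropic}, the restriction of $\lambda$ to $F_i$ is isotropic in $F_i$. In particular, $\lambda(F_i)=\dim F_i$.

\smallskip
\noindent\emph{Step 1: normalization.}
Let $K_i$ be the orthogonal projection of $K$ onto $F_i$. The body $K_1+\dots+K_r$ contains $K$ and has the same support function on $\bigcup_iF_i$. So replacing $K$ by this body does not decrease $\Phi$.

Next let $T$ act on each $F_i$ as multiplication by some $t_i>0$. Then
\[
 \Psi(TK,TE)-\Psi(K,E)=\sum_i\bigl(\dim F_i+\kappa(F_i)\bigr)\log t_i=q\sum_i\mu(F_i)\log t_i ,
\]
and hence $\Phi(TK)=\Phi(K)$. It therefore suffices to maximize over bodies $K_1+\dots+K_r$ in which each $K_i\subset F_i$ has volume $1$.

\smallskip
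\noindent\emph{Step 2: coercivity.}
For a traceless symmetric operator $H$ on $F_i$, let
\[
 \varphi(H)=\int_{F_i\cap\bS}\log|e^Hu|\,d\lambda .
\]
By Jensen's inequality, $\log|e^Hu|\ge\ip{Hu}{u}$, with equality only if $u$ is an eigenvector of $H$. Hence $\varphi(H)\ge\operatorname{tr}H=0$. If equality held for some $H\ne0$, the eigenspaces of $H$ would refine the decomposition, contrary to the choice of $r$.

The function $t\mapsto\varphi(tH)$ is convex and vanishes at $0$. By compactness of $\{\|H\|=1\}$, it follows that $\varphi(H)\ge c(\|H\|-1)$ for some $c>0$.

By John's theorem, a body $K_i$ of volume $1$ lies between two dilates of $e^{H_i}(B_2^n\cap F_i)$, where $H_i$ is traceless and the dilation factors depend only on $n$. So \eqref{Phi-bound} gives
\[
 \Phi(K_1+\dots+K_r)\le C-c\sum_i\|H_i\| .
\]
A normalized maximizing sequence therefore stays between two fixed balls, and Blaschke's selection theorem yields a maximizer.
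\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}, (i)$\Rightarrow$(ii)]
Let $K$ maximize $\Phi$. For an even $g\in C(\bS)$, let $K_t$ be the Wulff shape of $h_Ke^{tg}$. Put
\[
 E_t=E(K_t),\qquad W_t=\|\cdot\|_{E_t}^\alpha .
\]
By Lemma~\ref{lem-ellipsoid}, $W_t\to W_0$ locally uniformly. We have $\min_E\Psi(K,E)\le\Psi(K,E_t)$ and $h_{K_t}\le h_Ke^{tg}$. Together with Lemma~\ref{lem-var}(ii), this gives
\begin{align*}
 0\ge\Phi(K_t)-\Phi(K)
 &\ge\log J_{W_t}(K_t)-\log J_{W_t}(K)-tq\int g\,d\mu\\
 &=tq\Bigl(\int g\,dm_{W_0}(K)-\int g\,d\mu\Bigr)+o(t).
\end{align*}
Since $t$ may have either sign, the two integrals are equal. Both measures are even, so $m_{W_0}(K)=\mu$. A suitable dilate of $K$ then solves the problem with the ellipsoid $E_0$.
\end{proof}

\section{Failure for a fixed Euclidean structure}\label{sec-5}

In Proposition~\ref{prop-compact} and in Section~\ref{sec-6}, we fix an origin-symmetric star body $Q$ and put $W=\|\cdot\|_Q^\alpha$.

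\subsection{Compactness}

A sequence of solutions can degenerate only along a subspace whose mass is exactly $\dim L/q$.

\begin{prop}\label{prop-compact}
Let $K_j\in\cK$ and $\mu_j=m_W(K_j)$. Suppose that $\mu_j\to\mu$ weakly and that $\mu_j(L)\to\mu(L)$ for every subspace $L$. Then either $\mu=m_W(K)$ for some $K\in\cK$, or there is a proper subspace $L$ such that
\begin{equation}\label{critical}
 q\mu(L)=\dim L,\qquad \mu(L_0)<\mu(L)\quad\text{for every subspace }L_0\subsetneq L .
\end{equation}
\end{prop}

\begin{proof}
After dilating $K_j$, John's theorem provides positive definite matrices $A_j$ of operator norm $1$ with
\[
 B_2^n\subset A_j^{-1}K_j\subset\sqrt nB_2^n .
\]
Pass to a subsequence along which $A_j\to A$ and $A_j^{-1}K_j\to K'$. If $A$ is invertible, then $K_j\to AK'$, and $\mu=m_W(AK')$ by Lemma~\ref{lem-var}(i).

Otherwise $L=\ker A$ is proper, and the range of $A$ is $L^\perp$. The weight $W'=W\circ A$ is invariant under translations along $L$ and vanishes only on $L$. By \eqref{covariance} and Lemma~\ref{lem-var}(i),
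\[
 (A_j)_*\mu_j\longrightarrow\mu':=m_{W'}(K').
\]

Let $L_0\subset L$ be any subspace with $\mu(L_0)=\mu(L)$. We may assume that $A_jL_0$ converges to a subspace $L'$ of the same dimension. Every weak limit of $\mu_j|_{L_0}$ is at most $\mu|_{L_0}$ and has the same total mass. Hence $\mu_j|_{L_0}\to\mu|_{L_0}$, and the remainder $\mu_j-\mu_j|_{L_0}$ converges to a measure which vanishes on $L$.

Off $L$, the maps $u\mapsto A_ju/|A_ju|$ converge locally uniformly to a map with values in $L^\perp$. So $\mu'$ is the sum of a measure of mass $\mu(L)$ on $L'$ and a measure on $L^\perp$. Since $\mu'$ is not concentrated on a proper subspace, $L'+L^\perp=\R^n$. Counting dimensions, we obtain
\[
 L_0=L,\qquad L'\oplus L^\perp=\R^n,\qquad \mu'(L')=\mu(L).
\]
This proves the second assertion in \eqref{critical}.

For the first, let $\Pi$ be the projection onto $L$ along $L'^\perp$. Almost every normal of $K'$ lies in $L'\cup L^\perp$, and
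\[
 \ip{\Pi x}{u}=\ip{x}{u}\quad(u\in L'),\qquad \ip{\Pi x}{u}=0\quad(u\in L^\perp).
\]
The vector field $W'(x)\Pi x$ has divergence $(\dim L)W'$, because $W'$ is constant along $L$. Apply the divergence theorem, first to mollifications of $W'$, which have the same invariance. By \eqref{def-CW}, the result is
\[
 (\dim L)\,J_{W'}(K')=q\,C_{W'}(K',L').
\]
Thus $q\mu(L)=q\mu'(L')=\dim L$.
\end{proof}

\subsection{The counterexample}

\begin{proof}[Proof of Theorem~\ref{thm-fail}]
Take $W=|x|^\alpha$. Fix a unit vector $e$, let $\sigma$ be the uniform probability measure on $\bS$, and put
\[
 \mu_a=\frac a2(\delta_e+\delta_{-e})+(1-a)\sigma,\qquad 0<a\le a_*:=\frac{1+\alpha}{q}<1 .
\]
A proper subspace has mass $a$ if it contains $e$, and mass $0$ otherwise. So $\mu_a$ satisfies \eqref{HP} for $a<a_*$, but not for $a=a_*$.

For $\mu_{a_*}$, the only possible subspace in \eqref{critical} is $\R e$, and it is excluded because $qa_*=1+\alpha\ne1$. Suppose that $\mu_a$ were a $q$-th dual curvature measure of a body in $\cK$ along a sequence $a\uparrow a_*$. By Proposition~\ref{prop-compact}, the same would be true of $\mu_{a_*}$, contradicting Theorem~\ref{thm-main}. Hence there is $a<a_*$ for which $\mu=\mu_a$ is not such a measure.

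By Theorem~\ref{thm-main}, some linear image $\mu'=A_*\mu$ equals $\tC_q(K,\cdot)$ with $K\in\cK$. It consists of a pair of atoms of total mass $a$ and an absolutely continuous part. After a rotation the atoms lie at $\pm e$, and then $\mu'(L)=\mu(L)$ for every subspace $L$.
\end{proof}

\section{The complex of heavy subspaces}\label{sec-6}

\subsection{Discrete measures}

\begin{prop}\label{prop-discrete}
Let $\mu$ be an even probability measure with finite support. If $\cT(\mu)$ is not contractible, then $\mu$ is a limit in total variation of measures $m_W(K)$ with $K\in\cK$.
\end{prop}

\begin{proof}
The support of $\mu$ spans $\R^n$. Indeed, suppose that it lies in a hyperplane $H$. Then $H$ is heavy, and $L\cap H$ is heavy whenever $L$ is. The relations $L\supset L\cap H\subset H$ and the order homotopy theorem would make $\cT(\mu)$ contractible.

Let the support consist of the distinct pairs $\pm u_1,\dots,\pm u_N$, with masses $p_i=\mu(\{\pm u_i\})$. For $x\in\R^N$ put
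\[
 P(x)=\{y:\ |\ip{y}{u_i}|\le e^{x_i}\ \text{for all }i\},\qquad
 f(x)=\log J_W(P(x))-q\sum_ip_ix_i .
\]
We have $\log\rho_{P(x)}(\theta)=\min_i\bigl(x_i-\log|\ip{\theta}{u_i}|\bigr)$, and for almost every $\theta$ the minimizing index is unique. By dominated convergence, $f$ is of class $C^1$ and
\[
 \partial_if(x)=q\bigl[m_W(P(x))(\{\pm u_i\})-p_i\bigr].
\]
So it suffices to prove that $\inf|\nabla f|=0$.

\smallskip
\noindent\emph{Step 1: a piecewise linear model.}
For a nonempty proper subset $I\subset\{1,\dots,N\}$, let $r(I)$ be the rank of $\{u_i\}_{i\in I}$, and set
\[
 \phi(I)=q\sum_{i\in I}p_i-r(I)-\alpha\,\mathbf 1_{\{r(I)=n\}},\qquad
 t_I(x)=\Bigl(\min_{i\notin I}x_i-\max_{i\in I}x_i\Bigr)_+ .
\]
The functions $t_I$ are continuous, and for each $x$ the sets $I$ with $t_I(x)>0$ form a chain. We claim that, for a constant $C$ independent of $x$,
\begin{equation}\label{model}
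 |f-f_\infty|\le C,\qquad\text{where}\quad f_\infty=\sum_I\phi(I)\,t_I .
\end{equation}

List the $u_i$ in order of increasing $x_i$, and keep those which are not in the span of their predecessors. This gives a basis $u_{i_1},\dots,u_{i_n}$ with levels $b_l=x_{i_l}$, where $b_1\le\dots\le b_n$. Every $u_i$ is a linear combination of basis vectors of level at most $x_i$. Since there are only finitely many bases, the parallelotope
\[
 P'=\{y:\ |\ip{y}{u_{i_l}}|\le e^{b_l},\ 1\le l\le n\}
\]
satisfies $cP'\subset P(x)\subset P'$ with $c>0$ independent of $x$. As $W$ is comparable to $|y|^\alpha$, it follows that
\[
 f(x)=\sum_lb_l+\alpha b_n-q\sum_ip_ix_i+O(1).
\]

Let $I_s=\{i:x_i\le s\}$, so that $r(I_s)=\#\{l:b_l\le s\}$. Since $n+\alpha=q\sum_ip_i$, the main term above equals $\int_{\min x_i}^{\max x_i}\phi(I_s)\,ds$. This integral is $f_\infty(x)$, which proves \eqref{model}.

\smallskip
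\noindent\emph{Step 2: identification of the complex.}
Let $\Sigma$ be the order complex of $\{I:\phi(I)>0\}$. If $r(I)=n$, then $\phi(I)\le0$. Hence
\[
 I\mapsto\operatorname{span}\{u_i:i\in I\},\qquad L\mapsto\{i:u_i\in L\}
\]
are order-preserving maps between the vertex sets of $\Sigma$ and $\cT(\mu)$. One composition enlarges each $I$, and the other shrinks each $L$. By the order homotopy theorem, the two complexes are homotopy equivalent. So $\Sigma$ is not contractible.

\smallskip
\noindent\emph{Step 3: a high level set.}
Let $X=\{f\ge C+1\}$. By \eqref{model}, $f_\infty\ge1$ on $X$. We may therefore define a continuous map $\pi:X\to\Sigma$ by
\[
 \pi(x)=\frac{\sum_{\phi(I)>0}\phi(I)t_I(x)\,[I]}{\sum_{\phi(I)>0}\phi(I)t_I(x)},
\]
where $[I]$ is the vertex corresponding to $I$. In the other direction, put
\[
 \iota\Bigl(\sum_I\beta_I[I]\Bigr)=-(2C+1)\sum_I\frac{\beta_I}{\phi(I)}\,\mathbf 1_I\in\R^N .
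\]
At this point $\phi(I)t_I=(2C+1)\beta_I$ for every $I$, so $f_\infty=2C+1$. Thus $\iota$ maps $\Sigma$ into $X$, and $\pi\circ\iota$ is the identity.

Suppose now that $\inf|\nabla f|>0$. A partition of unity gives a bounded smooth vector field $Y$ on $\R^N$ with $\ip{\nabla f}{Y}\ge c>0$. Every trajectory of $Y$ reaches $X$, and the first entrance time is continuous in the starting point. So $X$ is a retract of $\R^N$, and hence it is nonempty and contractible. Then $\Sigma$, being a retract of $X$, is nonempty and contractible too. This contradicts Step 2.
\end{proof}

\subsection{General measures}

\begin{lem}\label{lem-approx}
Let $\mu$ be an even probability measure with $q\mu(L)\ne\dim L$ for every proper subspace $L$. There are finitely supported even probability measures $\mu_j$ such that $\mu_j\to\mu$ weakly,
\[
 \sup_L|\mu_j(L)-\mu(L)|\to0,
\]
and $\cT(\mu_j)=\cT(\mu)$ for all large $j$.
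\end{lem}

\begin{proof}
Remove from $\mu$ its restrictions to the lines of positive mass, then the restrictions of the remainder to the planes of positive mass, and so on. Only countably many subspaces occur at each stage. This gives a countable sum $\mu=\sum_F\mu_F$, where $\mu_F$ is even, is concentrated on the subspace $F$, and vanishes on every smaller subspace. Consequently,
\begin{equation}\label{pure}
 \mu(L)=\sum_{F\subset L}|\mu_F|\qquad\text{for every subspace }L .
\end{equation}

Take independent samples with law $\mu_F/|\mu_F|$. Almost surely their symmetrized empirical measures converge weakly to this law, and any $\dim F$ of the samples are linearly independent. In that event, a subspace not containing $F$ contains fewer than $n$ samples. Using finitely many $F$ and sufficiently large samples, and then renormalizing, we obtain measures $\mu_j$ with the two convergence properties.

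The last assertion follows once we know that $|q\mu(L)-\dim L|$ is bounded away from zero on proper subspaces. Suppose instead that $\dim L_j=k$, $0<k<n$, and $q\mu(L_j)\to k$. By a diagonal argument, we may assume that each $F$ either lies in all but finitely many $L_j$, or lies in only finitely many.

Let $L_0$ be the span of the subspaces of the first kind. It is spanned by finitely many of them, so $L_0\subset L_j$ for large $j$. By \eqref{pure}, $\mu(L_0)=\lim\mu(L_j)=k/q$.

Since $k<n$, we can enlarge $L_0$ to dimension $k$ by adding generic vectors, one at a time, without absorbing any further member of the countable family $\{F\}$. The resulting subspace $L$ has $q\mu(L)=\dim L$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-top}]
Normalize $|\mu|=1$ and take $\mu_j$ from Lemma~\ref{lem-approx}. For large $j$, Proposition~\ref{prop-discrete} gives $K_j\in\cK$ such that $m_W(K_j)$ is within $1/j$ of $\mu_j$ in total variation. These measures converge to $\mu$ weakly and on every subspace. The alternative \eqref{critical} is excluded by hypothesis. Hence Proposition~\ref{prop-compact} gives $K\in\cK$ with $m_W(K)=\mu$.
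\end{proof}

\section{Existence consequences}\label{sec-7}

\begin{cor}\label{cor-lines}
Let $q>n$, and let $\mu$ be an even probability measure with $q\mu(L)\ne\dim L$ for every proper subspace $L$. Suppose that either
\begin{enumerate}[(i)]
\item the heavy lines span $\R^n$, or
\item $n=2$ and the number of heavy lines is not one.
\end{enumerate}
Then for every origin-symmetric star body $Q$ there is $K\in\cK$ with $\tC_q(K,Q,\cdot)=\mu$.
\end{cor}

\begin{proof}
In case (i), choose $n$ independent heavy lines. The spans of their nonempty proper subfamilies are heavy, and they form a triangulated $(n-2)$-sphere in $\cT(\mu)$. Since $\cT(\mu)$ has dimension $n-2$, this sphere represents a nonzero reduced homology class. In case (ii), $\cT(\mu)$ is a discrete set which is not a single point. Apply Theorem~\ref{thm-top}.
\end{proof}

\begin{cor}\label{cor-discrete}
Let $q>n$, and let $\mu$ be a finitely supported even probability measure whose support spans $\R^n$. If $\mu(\{\pm u\})>1/q$ for every $u$ in the support, then $\mu=\tC_q(K,\cdot)$ for some origin-symmetric polytope $K$. When the support consists of exactly $n$ pairs, this condition is also necessary.
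\end{cor}

\begin{proof}
As in Corollary~\ref{cor-lines}, $\cT(\mu)$ is not contractible. A subspace satisfying the second condition in \eqref{critical} is spanned by atoms, so it is heavy and cannot satisfy the first. Propositions~\ref{prop-discrete} and~\ref{prop-compact} give a solution $K$. It is a polytope because $\tC_q(K,\cdot)$ has finite support.

For necessity, apply \eqref{HP} to the hyperplanes spanned by $n-1$ of the pairs.
\end{proof}

In particular, every finitely supported even measure whose support spans $\R^n$ is a $q$-th dual curvature measure for all sufficiently large $q$.

\begin{rmk}
The topological hypothesis in Theorem~\ref{thm-top} cannot be replaced by \eqref{HP}. The proof of Theorem~\ref{thm-fail} shows that $\mu_a$ is not a dual curvature measure for any $a<a_*$ close to $a_*$. For all but finitely many of these $a$, no proper subspace has $q\mu_a(L)=\dim L$. Every heavy subspace contains the heavy line $\R e$, so $\cT(\mu_a)$ is a cone.
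\end{rmk}

\end{document}
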